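\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Multiscale bounds for Kakeya problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Besicovitch sets in $\R^n$ have upper Minkowski dimension at least $0.6254(n-1)+1$ and Hausdorff dimension at least $0.6115(n-1)+1$, and we prove the Kakeya maximal estimate at the exponent $0.606n+0.3$. The best previous coefficients of $n$ were $0.5969\ldots$, $0.5969\ldots$ and $0.5857\ldots$ respectively.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Besicovitch set} is a subset of $\R^n$ containing a unit segment in each direction. The Kakeya conjecture comes in three strengths. The first two say that such a set has upper Minkowski dimension $n$, and that it has Hausdorff dimension $n$. The third concerns the maximal function $\mathcal K_\delta f(\omega)$, the largest average of $|f|$ over a tube of length $1$, radius $\delta$ and direction $\omega\in S^{n-1}$. It says that
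\begin{equation}\label{max}
\|\mathcal K_\delta f\|_q\le C_\eps\,\delta^{1-\frac np-\eps}\|f\|_p\qquad\text{for all }\eps>0
\end{equation}
whenever $1\le p\le n$ and $q\le(n-1)p'$. See \cite{W99} for background. Wang and Zahl \cite{WZ} proved the Hausdorff form for $n=3$, and the preprints \cite{OAI} announce the maximal form for $n=3$ and the Hausdorff form for $n=4$.

Here we consider high dimensions, and improve all three parts of the main theorem of Katz and Tao \cite{KT}.

\begin{theorem}\label{main}
Let $n\ge7$, and let $\alpha=1.67513\ldots$ be the root of $\alpha^3-4\alpha+2$ in $(1,2)$. Every Besicovitch set in $\R^n$ has upper Minkowski dimension at least
$$\frac{11+\alpha-3\alpha^2}{4+\alpha^2}\,(n-1)+1=(0.62546\ldots)(n-1)+1$$
and Hausdorff dimension at least
$$\Big(\frac12+\frac1{2\alpha(\alpha+1)}\Big)(n-1)+1=(0.61157\ldots)(n-1)+1.$$
The estimate \eqref{max} holds for $p=q=0.606n+0.3$. It also holds for $p=\frac{n-1}{\alpha}+1$ with the sharp exponent $q=n-1+\alpha$.
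\end{theorem}

For $2\le n\le6$ these statements already follow from \cite{W95} and \cite{KT}. The bounds in \cite{KT}, obtained by developing Bourgain's arithmetic method \cite{B99}, are $\frac{n-1}\alpha+1$ for the Minkowski dimension, $(2-\sqrt2)(n-4)+3$ for the Hausdorff dimension, and $p=\frac{4n+3}7$ with sharp $q$. Bloom observed (see \cite{T}) that the first of these also holds for the Hausdorff dimension. Hickman, Rogers and Zhang \cite{HRZ} and Zahl \cite{Z} proved \eqref{max}, and hence a Hausdorff bound, at
$$p=q=\max_{2\le j\le n}\min\Big(n-j+2,\frac{n^2+j^2+n-j}{2n}\Big)=(2-\sqrt2)n+O(1).$$
Measured against all of these, our Minkowski bound is new for $n\ge8$, our Hausdorff bound for $n=11,13$ and $n\ge15$, and our $p=q$ estimate for $n\ge25$.

We do not lower the sums-differences exponent $\alpha$ itself. The gain comes from the geometry at intermediate scales. Katz and Tao form subfamilies of lines by fixing a linear function $\nu$ of two intersecting lines. We shorten one of the two lines to length $\delta^{1/2}$. The subfamily then has no more directions than pass through a single $\delta^{1/2}$-ball, and these can be counted with an x-ray estimate. The idea of combining the ``grainy'' structure at scale $\delta^{1/2}$ with x-ray estimates and sums-differences is due to Katz, \L aba and Tao \cite{KLT}, \cite{LT2}, who used it to gain a small constant over $\frac{n+2}2$. Our subfamilies were also suggested by the planebrush of Katz and Zahl \cite{KZ}. We count with Shannon entropy, as in \cite{GR}.

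The plan of the paper is the following. Section \ref{basic} turns the advanced iteration of \cite{KT} into an x-ray estimate for arbitrary shadings. Section \ref{mink} applies this estimate at three scales and proves the Minkowski bound. Section \ref{maxsec} contains a two-scale inequality and the maximal estimates. Section \ref{haus} iterates that inequality to prove the Hausdorff bound.

None of the new exponents should be optimal, even for this method: the heuristic argument in Section \ref{mink} gives $0.636$ where we prove $0.625$.

\section{Notation}\label{notation}

We fix $n\ge7$ and put
$$m:=n-1,\qquad \gamma:=1/\alpha=0.596968\ldots,\qquad\beta:=1-\gamma=0.403031\ldots.$$
Points of $\R^n$ are written $(t,x)\in\R\times\R^m$, and $t$ is the \emph{height}. A \emph{line} is a pair $\ell=(u,v)\in[0,1)^{2m}$. Its \emph{slope} is $v$, and $\ell(t):=u+tv$. The slopes of $\ell',\ell_j$ are $v',v_j$, and so on.

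We write $[Z]_k$ for the result of rounding each coordinate of $Z$ down to $2^{-k}\Z$. Logarithms have base $2$, and $H$ and $I$ denote entropy and mutual information. Each argument takes place at a \emph{scale} $k$, and a vector inside $H$ or $I$ is rounded at scale $k$ unless we indicate otherwise. We write $A\preceq B$ if for each $\eps>0$ we have $A\le B+\eps k+C_\eps$, with $C_\eps$ independent of $k$ and of the random variables. We write $A\simeq B$ if $A\preceq B\preceq A$.

We say that $Z$ \emph{determines} $Z'$ if $H(Z'|Z)\preceq0$. We use submodularity in the following form, and in its conditional version: if each of $A,B$ determines $Z$, and $(A,B)$ determines $Z'$, then
\begin{equation}\label{submod}
H(Z)+H(Z')\preceq H(A)+H(B).
\end{equation}

A \emph{shaded line} at scale $k$ is a random pair $(\ell,t)$ with all coordinates in $2^{-k}\Z\cap[0,1)$. With $P:=(t,\ell(t))$ we define
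\begin{gather*}
L:=H(\ell),\qquad D:=H(v),\qquad M:=H(\ell|v),\qquad G:=H(P),\\
\mu:=H(\ell|P),\qquad\tau:=H(t|\ell),\qquad\Lambda:=k-\tau\ge0.
\end{gather*}
Informally, there are $2^D$ directions with $2^M$ lines in each, a proportion $2^{-\Lambda}$ of each line is shaded, and the shadings overlap with multiplicity $2^\mu$. We have $L=D+M$, $D\le mk$ and
\begin{equation}\label{G}
G=L+\tau-\mu.
\end{equation}

To \emph{sample a height on} $\ell_0$ is to draw from the law of $t$ given $\ell=\ell_0$. To \emph{sample a line through} $P_0$ is to draw from the law of $\ell$ given $[P]_k=[P_0]_k$. Each draw uses fresh randomness.

For $\eta>0$, a shaded line is \emph{$\eta$-two-ended} if $\mathbb P(t\in J\,|\,\ell)\le|J|^\eta$ for all dyadic intervals $J$ with $|J|\ge2^{-k}$. Under this hypothesis implicit constants may depend on $\eta$.

For two-ended lines, dividing by a difference of heights costs no entropy. To see this, consider boundedly many pairs of heights, each pair sampled independently on a copy of $\ell$. Let $R$ be the least integer in $[1,k]$ such that every pair differs by at least $2^{-R}$, and put $R=k+1$ if there is none. Then $\mathbb P(R>i)=O(2^{-\eta i})$, so $\E R$ and $H(R)$ are $O(1)$. Suppose that, when $R\le k$, one can compute $Z'$ from $Z$ to within $2^{O(R)-k}$ by a fixed rational formula whose terms are at most $2^{O(R)}$ and whose denominators are at least $2^{-O(R)}$ in size. Then $[Z']_k$ has $2^{O(R)}$ possible values given $([Z]_k,R)$, and so $Z$ determines $Z'$. When $R=k+1$ we set undefined quotients equal to zero; all our variables then have size at most $2^{O(k)}$, so the same count holds. We use this remark without further comment.

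\section{Single-scale iteration}\label{basic}

\begin{definition}
Let $0\le b\le1$ and $c,C\ge0$. We say that $X(b,c,C)$ holds if
$$\mu\preceq bD+(1-b)M+ck+C\Lambda$$
for all shaded lines. We say that $X_2(b,c,C)$ holds if, for each $\eta>0$, this is true of all $\eta$-two-ended shaded lines.
\end{definition}

Since $D,M,\Lambda=O(k)$, both statements are preserved under limits and convex combinations of $(b,c,C)$. We may apply $X(b,c,C)$ conditionally on any random variable $F$, by averaging over its values. Note that $bD+(1-b)M=bL+(1-2b)M$, and that conditioning does not increase $M$.

The aim of this section is the following x-ray estimate. Earlier ones are in \cite{W98}, \cite{LT1}, and in \cite{O}, which also uses the arithmetic method; compare also \cite{PZ}.

\begin{theorem}\label{xray}
We have $X(\beta,0,\gamma m)$ and $X_2(\beta,0,2\beta\gamma m+0.7)$.
\end{theorem}

The proof alternates between two lemmas. The first is a form of Wolff's two-ends reduction \cite{W95}.

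\begin{lemma}\label{twoends}
If $C\ge(1-b)m-c$, then $X_2(b,c,C)\implies X(b,c,C)$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. For each value of $\ell$, let $\pi$ be the conditional law of $t$. Choose a dyadic interval $J\subseteq[0,1)$ with $|J|\ge2^{-k}$ which maximizes $\pi(J)|J|^{-\eta}$, remove the piece $\pi|_J$ from $\pi$, and repeat until nothing remains. Each step removes at least a proportion $2^{-\eta k}$ of the remaining mass. The index of the piece containing $t$ thus has mean at most $2^{\eta k}$, and hence entropy at most $\eta k+O(1)$. Writing $J=[t_J,t_J+2^{-j})$ for the interval of that piece, we get $H(J|\ell)\le\eta k+O(1)$.

Let $S:=[\ell(t_J)]_j$ and $F:=(J,S)$. Given $F$, the pair
$$\tilde\ell:=\big[(2^j(\ell(t_J)-S),v)\big]_{k-j},\qquad\tilde t:=2^j(t-t_J)$$
is a shaded line at scale $k-j$. It is $\eta$-two-ended by the maximality of $J$. Denote its parameters, averaged over $F$, by tildes, and put $W:=H(\ell|\tilde\ell,F)$.

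Since $j$ has at most $k+1$ values, $P$ determines $F$, and so $\mu\preceq\tilde\mu+W$. Since $(v,\tilde\ell,F)$ determines $\ell$, we have $\tilde D+W\preceq D$. Also
$$\tilde M+W=H(\ell|\tilde v,F)\le M+m\E j,\qquad
\tilde\Lambda\le k-\E j-H(t|\ell,J)\preceq\Lambda-\E j+\eta k.$$
The hypothesis therefore gives
$$\mu\preceq bD+(1-b)M+ck+C\Lambda+\big((1-b)m-c-C\big)\E j+C\eta k.$$
The coefficient of $\E j$ is not positive, and $\eta$ is arbitrary.
\end{proof}

The second lemma is the corner argument of \cite[Section 4]{KT}. We sample all heights first and define the linear forms afterwards, so that no arithmetic pattern has to be found in the shading.

\begin{lemma}\label{iterate}
If $0\le b\le\frac12$, then $X(b,0,C)\implies X_2(b',0,C')$, where
$$b':=\frac{1+b}{3+2b-2b^2},\qquad C':=2b'C+\frac{2+b}{3+2b-2b^2}.$$
\end{lemma}

\begin{proof}
Let $(\ell_0,t_0)$ be a two-ended shaded line. Write $x_j:=\ell_j(t_j)$ and $P_j:=(t_j,x_j)$. For $j=1,2$ in turn, sample a line $\ell_j$ through $P_{j-1}$ and a height $t_j$ on $\ell_j$. For $j=0,1,2$ sample a further height $s_j$ on $\ell_j$, and let $Q_j:=(s_j,\ell_j(s_j))$. Define
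$$r_0:=s_0-t_0,\qquad\theta_j:=\frac{s_j-t_j}{s_j-t_{j-1}},\qquad r_j:=\theta_jr_{j-1},\qquad\nu_j:=x_j+r_jv_0,$$
and $F_j:=[(t_0,\dots,t_j,r_j,\nu_j)]_k$. Thus $F_0$ carries the same information as $(t_0,Q_0)$. For $j=1,2$ we have $t_j=\theta_jt_{j-1}+(1-\theta_j)s_j$, so up to rounding errors
\begin{equation}\label{nu}
\nu_j=\theta_j\nu_{j-1}+(1-\theta_j)\ell_j(s_j).
\end{equation}
We shall apply the hypothesis to $(\ell_j,s_j)$ conditionally on $F_j$, for $j=1,2$. Put
$$\mu_j:=H(\ell_j|Q_j,F_j),\qquad A_j:=H(x_j|F_j),\qquad Y:=2\mu+\tau-H(Q_1|t_0,Q_0).$$
By \eqref{G},
\begin{equation}\label{Y}
Y\ge3\mu-L.
\end{equation}

\emph{Densities.} Let $\Omega$ consist of the three lines and all the heights except $s_0,s_j$. Then $(\Omega,r_j)$ determines $F_j$, and $(\Omega,r_j,s_j)$ determines $s_0$. Hence
$$H(s_j|\ell_j,F_j)\succeq H(s_0,s_j|\Omega)-H(r_j)\succeq2\tau-k=k-2\Lambda.$$

\emph{Multiplicities.} By \eqref{nu}, $(F_{j-1},Q_j,t_j)$ determines $F_j$. Therefore
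\begin{align*}
\mu_j&\succeq H(\ell_j,s_j,t_j|F_{j-1})-H(Q_j,t_j|F_{j-1})\\
&\ge(A_{j-1}+\mu+2\tau)-H(Q_j|F_{j-1})-k.
\end{align*}
Here we used that $[x_{j-1}]_k=[\ell_j(t_{j-1})]_k$, and that $(\ell_j,s_j,t_j)$ is independent of $F_{j-1}$ given $[P_{j-1}]_k$. Moreover $A_0\simeq H(\ell_0|t_0,Q_0)\ge\mu+\tau-k$. It follows that
$$\mu_1\succeq Y-2\Lambda,\qquad\mu_2\succeq A_1+2\mu-L-\Lambda.$$

\emph{Sizes.} Let $N:=H(\ell_0,\ell_1|v_0,t_0,P_1)$. Since $(\ell_0,t_0,P_1)$ determines $\ell_1$, we have $N\preceq M$. Since $(x_j,F_j)$ determines $v_0$, we have
$$H(\ell_1|F_1)\preceq A_1+N,\qquad H(\ell_2|F_2)\preceq A_2+H(\ell_2|Z),$$
where $Z:=(v_0,t_0,t_1,P_2)$. Now $A_2\le H(x_2|t_2)\le G-\tau=L-\mu$. Conditional independence over $[P_1]_k$ gives $H(\ell_0,\ell_1|\ell_2,Z)=N$, so
$$H(\ell_2|Z)=H(\ell_0,\ell_1,\ell_2|Z)-N\le M+H(\ell_1,\ell_2|P_0,t_1,P_2)-N.$$
The last entropy equals $2\mu+2\tau-H(t_1|P_0)-H(P_2|t_1,P_0)$. This is at most $Y$, because $H(t_1|P_0)\ge\tau$ and the triples $(P_0,t_1,P_2)$ and $(Q_0,t_0,Q_1)$ have the same law after rounding.

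The two applications of the hypothesis now give
\begin{align*}
Y-2\Lambda&\preceq b(A_1+N)+(1-2b)M+2C\Lambda,\\
A_1+2\mu-L-\Lambda&\preceq b(L-\mu+M+Y-N)+(1-2b)M+2C\Lambda.
\end{align*}
Add $b$ times the second inequality to the first. Then $A_1$ cancels, leaving $(1-b^2)Y$ on the left and $(b-b^2)N$ on the right. Using \eqref{Y} and $N\preceq M$ we obtain
$$(3+2b-2b^2)\mu\preceq(1+b)L+(1-2b^2)M+\big(2(1+b)C+2+b\big)\Lambda,$$
that is, $\mu\preceq b'L+(1-2b')M+C'\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{xray}]
Two points sampled on a two-ended line determine it. Thus $L+2\tau\preceq2G$, which by \eqref{G} is $X_2(\frac12,0,0)$. Lemma \ref{twoends} gives $X(\frac12,0,\gamma m)$.

The map $b\mapsto b'$ is increasing on $[0,\frac12]$, sends $\frac12$ to $\frac37$, and has $\beta$ as its only fixed point there. So the two lemmas allow us to iterate $(b,C)\mapsto(b',\max(C',\gamma m))$, with $b$ decreasing to $\beta$. As $2b'\le\frac67$, the values of $C$ converge to the larger of $\gamma m$ and $\frac{2+\beta}{1-2\beta^2}$. The latter is $3.559\ldots<6\gamma$, so we obtain $X(\beta,0,\gamma m)$. One more use of Lemma \ref{iterate} gives the second claim, since $\frac{2+\beta}{3+2\beta-2\beta^2}<0.7$.
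\end{proof}

\begin{corollary}\label{full}
Let $\ell$ be a random line and $F$ a random variable, both with finite range. Let $s$ be uniform in $[0,1)$ and independent of $(\ell,F)$. Then, conditioning on the exact value of $s$,
$$H(\ell\,|\,\ell(s),F,s)\preceq\beta H(v|F)+\gamma H(\ell|v,F).$$
\end{corollary}

\begin{proof}
Apply Theorem \ref{xray} to $([\ell]_k,[s]_k)$ conditionally on $F$; here $\Lambda=0$. By independence, conditioning also on $s-[s]_k$ changes nothing. Finally $\ell(s)=[\ell]_k([s]_k)+O(2^{-k})$.
\end{proof}

\section{Minkowski}\label{mink}

Let $E$ be a Besicovitch set of upper Minkowski dimension $dm+1$. By countable subadditivity and an affine change of variables, we may assume that $E$ contains $\{(t,\ell(t)):0\le t\le1\}$ for a family of lines whose slopes have positive outer measure.

Let $K$ be large. For each dyadic cube of side $2^{-K}$ containing one of these slopes, select one corresponding line, and let $\ell$ be uniform among the selected lines. Let $t,s$ be uniform in $[0,1)$, with $\ell,t,s$ independent. In this section \emph{all entropies are conditioned on the exact values of $t$ and $s$}, and constants may depend on $E$ but not on $K$. For $k\le K$ put
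$$g(k):=H([\ell(t)]_k),\qquad M(k):=H([\ell]_k\,|\,[v]_k).$$
Then $H([v]_k)=mk+O(1)$. Corollary \ref{full} and the definition of $d$ give
\begin{equation}\label{onescale}
\gamma mk+\beta M(k)\preceq g(k)\preceq dmk.
\end{equation}
This is strong when $M(k)$ is large. The main result of this section handles the opposite case.

\begin{theorem}\label{three}
Let $k=3h\le K$, and write $g_i:=g(ih)$, $M_i:=M(ih)$. Then
\begin{multline*}
(2+2\gamma)(g_3-g_2)+3\gamma g_2-2\gamma g_1\succeq(1+3\gamma+2\gamma^2)mh\\
+\gamma(M_2-M_1)+(1+2\gamma^2)(M_3-M_2)-(4\gamma^2-\gamma)M_3.
\end{multline*}
\end{theorem}

Let us deduce the Minkowski bound. Take $K=6^{2J}$, and let $\bar g$ and $\bar M$ be the averages of the bounded quantities $g(h)/(mh)$ and $M(h)/(mh)$ over $h\in\{2^i3^j:J\le i,j<2J\}$. Dilating this set by $2$ or $3$ changes a proportion $1/J$ of its elements. So, as $J\to\infty$, the averages of $g_i/(mh)$ and $M_i/(mh)$ are $i\bar g+o(1)$ and $i\bar M+o(1)$. Up to errors $o(1)$, Theorem \ref{three} and \eqref{onescale} become
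$$(2+6\gamma)\bar g\ge1+3\gamma+2\gamma^2-(10\gamma^2-4\gamma-1)\bar M,\qquad\gamma+\beta\bar M\le\bar g\le d.$$
Since $10\gamma^2-4\gamma-1>0$ we can eliminate $\bar M$. Using $2\gamma^3=4\gamma^2-1$ we find
$$d\ge\frac{1+\gamma-5\gamma^2+8\gamma^3}{1+4\gamma^2}=\frac{11+\alpha-3\alpha^2}{4+\alpha^2},$$
as claimed in Theorem \ref{main}.

\medskip
\emph{Heuristic argument.} Suppose that $E$ looks the same at all scales and that $M(k)=0$. Work at resolution $\rho^2$. Take two lines $\ell,\ell'$ meeting at height $t$, and set $\nu=v-\rho v'$. For every $r$, the two points $\ell(t+r)$ and $\ell'(t+\rho r)$ determine $\nu$. Now fix $\nu$ and the $\rho$-ball containing the intersection. If $v'$ has $\rho^{-am}$ values at resolution $\rho$ in this ball, then $\ell$ ranges over at most $\rho^{-am}$ lines. By Cauchy--Schwarz these lines have multiplicity at least $\rho^{-(a+1-2d)m}$. So Theorem \ref{xray} gives $\gamma a\le2d-1$. With $a=1-d$ this already yields $d\ge0.614$.

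A third scale lets us replace $v'$ by a sum of slopes taken from two different scales. Such a sum has $a\ge3-4d$, which yields $d\ge0.636$. In the rigorous proof we pay for dependence between the scales.

\begin{proof}[Proof of Theorem \ref{three}]
Put $\rho:=2^{-h}$, $r:=s-t$, $x:=\ell(t)$ and $y:=\ell(s)$. For a vector $Z$ we abbreviate $Z_i:=[Z]_{ih}$. Define
$$f(i,j):=H(x_i,v_j),\qquad\Gamma:=g_3-g_2,\qquad\Theta:=f(3,3)-f(2,2).$$
Then $f(i,i)\simeq imh+M_i$.

Two remarks will be used throughout. First, division by $r$ costs entropy $O(1+\log(1/|r|))$, which has bounded mean. Second, the laws of $s$, $t+\rho r$ and $t-\rho^2r$ are within $O(\rho)$ of uniform in total variation, and all entropies at a fixed height are $O(h)$. So $f(i,j)$ and $g_i$ change by $O(1)$ if $t$ is replaced by one of these heights.

Given $t$, draw a line $\ell'$ from the law of $\ell$ given $(x_3,v_1)$, and a line $\ell''$ from the law of $\ell$ given $x_3$, using fresh randomness. For fixed $(t,s)$ each has the law of $\ell$. Also $v'_1=v_1$ and $\ell'(t)_3=\ell''(t)_3=x_3$. Set
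\begin{gather*}
w:=v'-\rho v'',\qquad S:=(x_2,v_1),\qquad T:=H(w_2|S),\\
\kappa:=I(x_3;v_2|x_2)=\Gamma-f(3,2)+f(2,2),\qquad\iota:=I(v'_2;v''_1|x_2).
\end{gather*}
We bound the error terms $\kappa,\iota$, and then estimate $T$ from both sides.

\emph{The error terms.} The chain rule gives $I(v_2';x_3|S)=\kappa-I(v_1;x_3|x_2)$. As $\ell''$ is independent of $\ell'$ given $x_3$, it also gives
$$I(v_1'';x_3|x_2,v_2')=I(v_1'';x_3,v_2'|x_2)-\iota=I(v_1;x_3|x_2)-\iota.$$
Adding these,
\begin{equation}\label{info}
I(v_2',v_1'';x_3|S)=\kappa-\iota.
\end{equation}
In particular $\iota\le\kappa$. Next, for each $t$ apply Corollary \ref{full} with $F=(x_2,v_2)$. Since $(y_3,v_2)$ determines $x_2$, its left side is $\simeq f(3,3)-f(3,2)=\Theta-\Gamma+\kappa$. Its right side is $\preceq\beta\Theta+(\gamma-\beta)M_3$. Hence
\begin{equation}\label{kappa}
\iota\le\kappa\preceq\Gamma-\gamma\Theta+(2\gamma-1)M_3.
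\end{equation}

\emph{The lower bound.} Let $y':=\ell'(s)$ and $y'':=\ell''(t+\rho r)$. Up to errors $O(\rho^3)$,
$$y'=x+rv',\qquad y''=x+\rho rv'',\qquad y'-y''=rw.$$
So the pairs $(x_2,w_2)$ and $(y_2',y_2'')$ each determine $(x_1,w_2)$, and together they determine $(x_2,v_2',v_1'')$. Put $U:=H(v_1''|x_2,v_2')=f(2,1)-g_2-\iota$. The four terms of \eqref{submod} satisfy
\begin{align*}
H(x_2,w_2)&\simeq f(2,1)+T,\\
H(y_2',y_2'')&\preceq H(y_2',v_1')+H(y_2''|y_1'')\simeq f(2,1)+g_2-g_1,\\
H(x_2,v_2',v_1'')&=f(2,2)+U,\\
H(x_1,w_2)&\succeq H(x_1)+H(v_2'|x_1,v_1'')\\
&=f(1,2)+H(v_1''|x_1,v_2')-H(v_1''|x_1)\\
&\succeq2mh+U-f(1,1)+g_1.
\end{align*}
In the first line we used that $w_2$ determines $v_1$, and in the second that $(y_2',v_1')$ determines $y_1''$. Thus \eqref{submod} gives
\begin{equation}\label{lower}
T\succeq3mh+M_2-M_1+2g_1-3g_2-2\iota.
\end{equation}

\emph{The upper bound.} Let $z:=x+\rho rw$. We first show that $z$ has little more entropy than a point of $E$, by a variant of the Kaimanovich--Vershik inequality \cite{KV}. Let $z':=\ell'(t+\rho r)$ and $z'':=\ell''(t-\rho^2r)$. Up to errors $O(\rho^3)$,
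$$z=z'-\rho^2rv''=z''+\rho rv'.$$
So the pairs $(z_3',v_1'')$ and $(z_3'',v_2')$ each determine $z_3$, and together they determine $(x_3,v_2',v_1'')$. Since $S$ determines $(z_2',v_1')$ and $z_2''$, we have
\begin{align*}
H(z_3',v_1''|S)&\preceq\big(f(3,1)-f(2,1)\big)+\big(f(2,1)-g_2\big),\\
H(z_3'',v_2'|S)&\preceq\Gamma+\big(f(2,2)-f(2,1)\big),
\end{align*}
while conditional independence gives
$$H(x_3,v_2',v_1''|S)=\big(f(3,2)-f(2,1)\big)+\big(f(3,1)-g_3\big).$$
By \eqref{submod}, $H(z_3|S)\preceq\Gamma+\kappa$. As $(y_3,v_2)$ determines $S$, it follows that
$$H(y_3,v_2,z_3)\preceq f(3,2)+\Gamma+\kappa.$$
On the other hand $w$ is independent of $\ell$ given $(x_3,v_1)$, and $(v_2',v_1'')$ determines $w_2$. So by \eqref{info},
$$H(\ell_3,z_3)\simeq f(3,3)+H(w_2|x_3,v_1)\succeq f(3,3)+T-\kappa+\iota.$$

Now let $\nu:=v-\rho w$ and $F:=(x_2,v_2,\nu_3)$. Since $y-z=r\nu$, the triple $(y_3,v_2,z_3)$ determines $F$. Subtracting the last two displays,
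$$H(\ell_3|y_3,F)\succeq T+\Theta-2\Gamma-\kappa+\iota.$$
Since $(F,w_2)$ determines $v_3$, we also have $H(v_3|F)\preceq T$. For each $t$ the pair $(\ell,F)$ is independent of $s$, so Corollary \ref{full} gives $H(\ell_3|y_3,F)\preceq\beta T+\gamma M_3$. Therefore
\begin{equation}\label{upper}
\gamma T\preceq2\Gamma-\Theta+\gamma M_3+\kappa-\iota.
\end{equation}

When we combine \eqref{lower} and \eqref{upper}, the error terms contribute $\kappa+(2\gamma-1)\iota\le2\gamma\kappa$. By \eqref{kappa},
$$\gamma(3mh+M_2-M_1+2g_1-3g_2)\preceq(2+2\gamma)\Gamma-(1+2\gamma^2)\Theta+(4\gamma^2-\gamma)M_3.$$
Since $\Theta\simeq mh+M_3-M_2$, this is the theorem.
\end{proof}

\section{Maximal function}\label{maxsec}

For the other two problems we cannot average over scales, and we must allow arbitrary shadings. We use only the first half of the heuristic argument.

Given a two-ended shaded line at scale $k=2h$, we denote by bars the parameters of $([\ell]_h,[t]_h)$. This is a two-ended shaded line at scale $h$. Put $\Lambda_f:=h-H(t|\ell,[t]_h)\ge0$. Since $\bar\tau\ge H([t]_h|\ell)$ and $D-\bar D\le mh$, we have
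\begin{equation}\label{split}
\bar\Lambda+\Lambda_f\le\Lambda,\qquad L-\bar L\le mh+M-\bar M.
\end{equation}

\begin{theorem}\label{two}
For two-ended shaded lines at scale $k=2h$ we have
$$2\mu\preceq mh+(1+\gamma)M+(1+\beta)\bar\mu-\bar M+(2\gamma m+1)\Lambda-\gamma m\bar\Lambda.$$
\end{theorem}

\begin{proof}
Sample a line $\ell'$ through $P$ and a height $s$ on $\ell$. Sample a height $s'$ on $\ell'$, conditioned to satisfy $[s']_h=[t]_h$. Both $(\ell,s)$ and $(\ell',s')$ have the law of $(\ell,t)$. Let $Q:=(s,\ell(s))$, $Q':=(s',\ell'(s'))$, and
$$\sigma:=\frac{s'-t}{s-t},\qquad\nu:=v-\sigma v',\qquad F:=([P]_h,t,[\sigma]_k,[\nu]_k).$$
We shall apply Theorem \ref{xray} to $(\ell,s)$ conditionally on $F$.

Let $j$ be the largest integer in $[0,h]$ with $|s'-t|\le2^{-h-j}$, and set
$$w:=(j,[v']_{h-j}),\qquad W:=H([v']_h\,|\,[P]_h,w)\le m\E j.$$
Note that $(P,Q')$ determines $w$, and that $(\sigma,w)$ determines $\sigma v'$.

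\emph{Density.} The tuple $(\ell,\ell',t,\sigma)$ determines $F$, and $(t,s,\sigma)$ determines $s'$. With $R$ as in Section \ref{notation} for the pair $t,s$, we have $|\sigma|\le2^{R-h-j}$, so $H(\sigma)\preceq h-\E j$. Hence
$$H(s|\ell,F)\succeq H(s,s'|\ell,\ell',t)-H(\sigma)\succeq k-(\Lambda+\Lambda_f-\E j).$$

\emph{Size.} The pair $(F,w)$ determines $v$, and $H([v']_h\,|\,[P]_h)\simeq\bar\mu$. Since $H(j)\preceq0$, we get
$$H(v|F)\preceq H(w\,|\,[P]_h)\simeq\bar\mu-W.$$

\emph{Multiplicity.} We have $|Q'-P|=O(2^{-h})$ and $(s-t)\nu=\ell(s)-\ell'(s')+O(2^{-k})$. So $(t,Q,Q')$ determines $F$, and
$$H(\ell|Q,F)\succeq H(\ell,t,s,Q')-H(t,Q,Q').$$
Write $V:=H([v]_h|P)$. By conditional independence the first term on the right is $L+2\tau+H(Q'|P)$, and
$$H(Q'|P)\succeq H(s',w|P)\ge H(s',[v']_h|P)-W\ge V+h-\Lambda_f-W.$$
Since $(t,Q,[v]_h)$ determines $[Q']_h$, the second term satisfies
$$H(t,Q,Q')\preceq H(t)+H(Q,[v]_h)+H(Q'\,|\,[Q']_h)\preceq k+(G+V)+(G-\bar G).$$
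Thus $V$ cancels. Using \eqref{G} at both scales, and then \eqref{split}, we obtain
$$H(\ell|Q,F)\succeq2\mu-L+\bar L-\bar\mu-W-\Lambda.$$

Theorem \ref{xray} now gives
$$2\mu-L+\bar L-\bar\mu-W-\Lambda\preceq\beta(\bar\mu-W)+\gamma M+\gamma m(\Lambda+\Lambda_f-\E j).$$
The claim follows from $W\le m\E j$ and \eqref{split}.
\end{proof}

Rounding from scale $k$ to scale $k-1$ changes every parameter by $O(1)$. So in proving statements of the form $X_2$ we may assume that $k$ is even.

\begin{corollary}\label{pp}
If $n\ge12$ and $p=0.606n+0.3$, then $X(0,n-p,p-1)$ holds.
\end{corollary}

\begin{proof}
Let $C:=2\beta\gamma m+0.7$. By Theorem \ref{xray}, two-ended lines satisfy $\mu\preceq\beta mk+\gamma M+C\Lambda$. In particular we have
\begin{equation}\label{first}
X_2(0,\ 0.4031m,\ 0.4812m+0.7).
\end{equation}
Insert the same bound for $\bar\mu$ into Theorem \ref{two}. As $(1+\beta)\gamma<1$, $(1+\beta)C>\gamma m$ and $\bar\Lambda\le\Lambda$, we get
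$$2\mu\preceq(1+\beta+\beta^2)mh+2M+\big(1+\gamma m+(1+\beta)C\big)\Lambda,$$
and so
\begin{equation}\label{second}
X_2(0,\ 0.3914m,\ 0.6361m+1).
\end{equation}
Take the convex combination of \eqref{first} and \eqref{second} which gives the latter weight $0.78-8/m\in(0,1)$. Its second parameter is at most $0.394m+0.094=n-p$, and its third is at most $0.603m-0.2<p-1$. Now apply Lemma \ref{twoends}.
\end{proof}

We can now prove the maximal estimates. Let $N=2^k$ and $0<\lambda\le1$. Let $\T$ be a set of lines with coordinates in $N^{-1}\Z$ and distinct slopes, and let $E\subset N^{-1}\Z^n$. Suppose that each $\ell\in\T$ has at least $\lambda N$ heights $t\in N^{-1}\Z\cap[0,1)$ with $[(t,\ell(t))]_k\in E$. By the standard discretization and restricted weak-type reduction (see \cite{W95} and \cite[Section 5]{KT}), the estimate \eqref{max} for given $p\le q$ follows if one always has
\begin{equation}\label{rwt}
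\#E\ge c_\eps N^{-\eps}(\lambda N)^p\,(\#\T/N^m)^{p/q}.
\end{equation}

Choose $\ell$ uniformly from $\T$, and then $t$ uniformly from these heights. Then $L=D=\log\#\T$, $M=0$ and $\Lambda\le\log(1/\lambda)$. By \eqref{G},
\begin{equation}\label{count}
\log\#E\ge L+k-\Lambda-\mu.
\end{equation}
Theorem \ref{xray} bounds the right side below by $\gamma L+k-(1+\gamma m)\Lambda$, up to the errors allowed by $\preceq$. This is \eqref{rwt} for $p=1+\gamma m$ and $q=m+\alpha$. Corollary \ref{pp} bounds it below by $L+(p-m)k-p\Lambda$, which is \eqref{rwt} for $p=q=0.606n+0.3$ when $n\ge12$. When $n\le11$ this exponent is smaller than $1+\gamma m$, and the estimate follows from the previous one by H\"older's inequality and interpolation with the trivial case $p=1$.

\section{Hausdorff}\label{haus}

For the Hausdorff problem the coefficient of $\Lambda$ does not matter, and we can feed Theorem \ref{two} back into itself.

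\begin{definition}
We say that $K(a)$ holds if there is a constant $C$ such that all two-ended shaded lines satisfy
$$2\mu\preceq amk+(1+\gamma)M+C\Lambda.$$
\end{definition}

\begin{theorem}\label{hausiter}
We have $K(a)\implies K\big(\frac{1+\beta\gamma+\beta a}2\big)$.
\end{theorem}

\begin{proof}
We may take $k=2h$. Write $(1+\beta)\bar\mu=2\beta\bar\mu+\gamma\bar\mu$. Estimate the first summand by $K(a)$ and the second by Theorem \ref{xray}. Since $\beta(1+\gamma)+\gamma^2=1$ and $\bar\Lambda\le\Lambda$, this gives
$$(1+\beta)\bar\mu\preceq(\beta a+\beta\gamma)mh+\bar M+O(\Lambda).$$
On substituting into Theorem \ref{two}, the term $\bar M$ cancels and the claim follows.
\end{proof}

Theorem \ref{xray} implies $K(2\beta)$. Iterating Theorem \ref{hausiter}, we obtain $K(a)$ for every $a>\frac{1+\beta\gamma}{1+\gamma}$. By Lemma \ref{twoends}, for each such $a$ we have $X(0,am/2,C)$ for some $C$.

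Suppose that a Besicovitch set has Hausdorff dimension less than $d$. Cover it by small dyadic cubes, at most $2^{dk}$ of which have side $2^{-k}$ for each $k$. The usual pigeonholing with weights $k^{-2}$ (see \cite{B91}, \cite{W99}) gives, for arbitrarily large $k$, a configuration $\T,E$ as in Section \ref{maxsec} with
$$\lambda\gtrsim k^{-2},\qquad\#\T\gtrsim k^{-2}2^{mk},\qquad\#E\lesssim2^{dk}.$$
Here $L\simeq mk$, $M=0$ and $\Lambda\simeq0$, so \eqref{count} gives $d\ge m+1-am/2$. Letting $a$ decrease to $\frac{1+\beta\gamma}{1+\gamma}$, we conclude that
$$d\ge\frac{1+\gamma+\gamma^2}{2+2\gamma}\,m+1=\Big(\frac12+\frac1{2\alpha(\alpha+1)}\Big)(n-1)+1.$$
This completes the proof of Theorem \ref{main}.

\end{document}
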